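\documentclass[10pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{fullpage}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue,urlcolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{athm}{Theorem}
\renewcommand{\theathm}{\Alph{athm}}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\bF}{\mathbb{F}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\Zp}{\widehat{\mathbb{Z}}'}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Div}{\operatorname{Div}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\ab}{\mathrm{ab}}
\renewcommand{\geq}{\geqslant}
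\renewcommand{\leq}{\leqslant}

\title{Tame fundamental groups determine the Zariski topology of $M_{0,n}$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14H30, 14G32, 14G17, 14H10}
\keywords{Tame fundamental groups, anabelian geometry, positive characteristic, arc-cyclic covers, generalized Hasse--Witt invariants}

\begin{document}

\begin{abstract}
Tamagawa conjectured that the tame fundamental group of a hyperbolic curve over an algebraically closed field of characteristic $p$ determines the corresponding point of moduli space. Yang conjectured more strongly that open homomorphisms between these groups exist only along specializations. We prove both conjectures for smooth curves of genus $0$ over arbitrary algebraically closed fields of characteristic $p$. Earlier results treated the closed points of the moduli space $M_{0,n}$. It follows that the loci where a given finite solvable group is a tame Galois group form a basis for the Zariski topology of $M_{0,n}$. The proof detects any polynomial relation among cross-ratios in a tower of two arc-cyclic covers.
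\end{abstract}

\maketitle

\section*{Introduction}

Over an algebraically closed field of characteristic $0$, the fundamental group of a curve depends only on its genus and its number of punctures. In characteristic $p>0$ it varies with the curve, as Tamagawa showed in \cite{Tam99,Tam03}. Let $M_{g,n}$ be the coarse moduli space over $\bF_p$ of smooth curves of genus $g$ with $n$ unordered punctures, where $2g-2+n>0$. A curve of this type over any algebraically closed field of characteristic $p$ defines a point $s$ of the scheme $M_{g,n}$. Its tame fundamental group depends only on $s$, and we denote it by $\Pi(s)$. If $s'$ lies in the closure of $s$, then Grothendieck's specialization map is a surjection $\Pi(s)\to\Pi(s')$ \cite[Expos\'e XIII]{SGA1}.

Tamagawa's \emph{weak Isom-version conjecture} \cite[Conjecture 2.2]{Tam02} predicts that $\Pi(s)\cong\Pi(s')$ only when $s=s'$. Yang proposed the following strengthening, called the \emph{weak Hom-version conjecture}; see \cite[\S 1.2]{HYZ24} and \cite{Yang20}.

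\begin{conj}\label{conj:hom}
Let $s,s'\in M_{g,n}$. There is an open continuous homomorphism $\Pi(s)\to\Pi(s')$ if and only if $s'\in\overline{\{s\}}$.
\end{conj}

We prove the conjecture in genus $0$, using only a solvable quotient of the fundamental group.

\begin{athm}\label{athm:main}
Let $p$ be any prime, let $n\geq3$, and let $s,s'$ be arbitrary points of $M_{0,n}$. The following are equivalent.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $s'\in\overline{\{s\}}$.
\item There is an open continuous homomorphism $\Pi(s)\to\Pi(s')$.
\item Every finite solvable quotient of $\Pi(s')$ of derived length at most $5$ is a quotient of $\Pi(s)$.
\end{enumerate}
\end{athm}

Tamagawa's conjecture in genus $0$ is a special case.

\begin{cor}\label{cor:isom}
Let $S$ and $C$ be smooth connected curves over algebraically closed fields of characteristic $p$, where $S$ has genus $0$ and $n\geq3$ punctures. Their tame fundamental groups are isomorphic if and only if $C$ has genus $0$ and $n$ punctures and defines the same point of $M_{0,n}$ as $S$.
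\end{cor}

For a finite group $G$, let $U_G\subset M_{0,n}$ be the set of points $s$ such that $G$ is a quotient of $\Pi(s)$. Following Yang \cite{Yang20}, give the set $\Pi_{0,n}$ of isomorphism classes of the groups $\Pi(s)$ the topology generated by the images of the sets $U_G$. The next result is his \emph{homeomorphism conjecture} for smooth curves of genus $0$.

\begin{cor}\label{cor:homeo}
The sets $U_G$, with $G$ solvable of derived length at most $5$, form a basis for the Zariski topology of $M_{0,n}$. The map $M_{0,n}\to\Pi_{0,n}$, $s\mapsto\Pi(s)$, is a homeomorphism.
\end{cor}

Earlier work on these conjectures concerns closed points, that is, curves defined over $\overline{\bF}_p$. When $s\in M_{0,n}$ is closed, Tamagawa proved the Isom-version \cite[Theorem 0.2]{Tam03}, and Hu, Yang and Zong proved the Hom-version \cite[Theorem 1.1]{HYZ24}. Yang \cite{Yang20} extended the latter to stable curves and to maximal prosolvable quotients. This settles the case $n=4$, where the only non-closed point is the generic one. In any genus, Raynaud \cite{Ray02}, Pop--Sa\"idi \cite{PS03} and Tamagawa \cite{Tam04} showed that only finitely many closed points share a given tame fundamental group. The case of non-closed points is recorded as open in \cite[\S 2.2]{HYZ24}. It first arises for the generic point of a curve in the surface $M_{0,5}$, and it is the new content of Theorem \ref{athm:main}. We do not treat positive genus or singular curves.

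Tamagawa's method detects linear relations with constant coefficients among the coordinates of the punctures. At a non-closed point the coordinates are transcendental, and one has to detect a polynomial relation of arbitrary degree. For this we borrow the strategy by which Wu and Ye \cite{WY26} prove that pure braid groups are RFRS. A cyclic cover of the sphere branched at two punctures, which they call an \emph{arc-cyclic cover}, has genus $0$. Such covers can therefore be stacked, with new branch points each time, and the homology of every floor is generated by loops around punctures. Wu and Ye choose a tower that makes a given loop visible in homology, and they lift a group action through it by controlling the boundary. We choose a tower that makes a given polynomial visible to a character, and we lift a homomorphism through it by controlling the punctures. In the following statement $\gamma(\chi)$ is the generalized Hasse--Witt invariant (Definition \ref{def:gamma}).

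\begin{athm}\label{athm:tower}
Let $d\geq1$ and $P\in\overline{\bF}_p[X_1,\dots,X_d]$. There are integers $m,M,N\geq2$ prime to $p$ with the following property. Let $k\supset\overline{\bF}_p$ be algebraically closed, let $S=\bP^1_k\setminus\{0,1,\infty,\lambda_1,\dots,\lambda_d\}$ have $d+3$ punctures, and form the tower of arc-cyclic covers
\[
S_2\longrightarrow S_1\longrightarrow S,\qquad x=y^m,\quad 1-y=z^M .
\]
Then the tame fundamental group of $S_2$ has a character $\chi$ of order dividing $N$, whose exponents at the punctures are prescribed by $P$ alone, such that
\[
\gamma(\chi)\neq0\quad\Longleftrightarrow\quad P(\lambda_1,\dots,\lambda_d)\neq0 .
\]
\end{athm}

Towers of this kind appeared earlier in the work of Anderson and Ihara on higher circular units \cite{AI88}. Tamagawa \cite{Tam99,Tam03} already uses one such cover to place roots of unity among the punctures. Generalized Hasse--Witt invariants and their computation by coefficients of polynomials are classical; see \cite{Nak83,Bouw01,Tam03}. For the full tame fundamental group, the recovery of the punctures and of the field structure on the roots of unity is due to Tamagawa \cite[\S 5]{Tam03} in the case of isomorphisms, and to \cite{HYZ24,Yang20} in the case of surjections. We give a short proof in genus $0$, based on their ideas, because we need it for quotients of bounded derived length.

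In \S\ref{sec:hw} we compute $\gamma(\chi)$ in the case we need and compare it along a surjection. We prove Theorem \ref{athm:tower} in \S\ref{sec:tower}. The first cover turns $P$ into a coefficient of a product of linear factors, which involve arbitrary constant multiples of the punctures. The second cover replaces these multiples by true punctures. In \S\ref{sec:control} we show that a surjection of fundamental groups matches the punctures, and continues to do so after an arc-cyclic cover. Theorem \ref{athm:main} and its corollaries follow in \S\ref{sec:moduli}. Apart from standard facts in \cite{SGA1}, the only outside result needed for Theorem \ref{athm:main} is Tamagawa's formula for the genus (Theorem \ref{thm:average}).

\section{Generalized Hasse--Witt invariants}\label{sec:hw}

Put $\bF=\overline{\bF}_p$, and let $\mu_N\subset\bF^\times$ be the group of $N$-th roots of unity for $N$ prime to $p$. Base fields are algebraically closed and come with an embedding of $\bF$. Curves are smooth and connected, and homomorphisms are continuous. A curve is \emph{planar} if it is the complement of at least three points in $\bP^1$. We write $[u^j]R$ for the coefficient of $u^j$ in $R$.

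Let $\Pi(C)$ be the tame fundamental group of a curve $C$. It is topologically finitely generated. If $C$ has genus $g$ and $n\geq1$ punctures, then $\Pi(C)^{\ab}/N\cong(\bZ/N)^{2g+n-1}$ for $N$ prime to $p$ \cite[XIII, Corollaire 2.12]{SGA1}. A \emph{character} of $C$ is a homomorphism from $\Pi(C)$ to the discrete group $\bF^\times$. A unit $F$ on $C$ defines the Kummer character
\[
\chi_{F,N}\colon\Pi(C)\to\mu_N,\qquad g\mapsto g(F^{1/N})/F^{1/N}.
\]
Let $S$ be planar, and let $\Div^0(S)$ be the group of divisors of degree $0$ supported on its punctures. Every such divisor is principal, and $S$ has trivial Picard group. Hence Kummer theory gives an isomorphism
\begin{equation}\label{eq:kummer}
\Hom(\Pi(S),\bF^\times)\cong\Div^0(S)\otimes\bZ_{(p)}/\bZ,\qquad \chi_{F,N}\mapsto\operatorname{div}(F)\otimes\tfrac1N .
\end{equation}
Thus a character of a planar curve is determined by its exponents at the punctures.

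\begin{defn}\label{def:gamma}
Let $\chi$ be a character of $C$ with kernel $H$. The group $\Pi(C)$ acts on $\Hom(H,\bF)$ by $(g\theta)(h)=\theta(g^{-1}hg)$. The \emph{generalized Hasse--Witt invariant} $\gamma(\chi)$ is the dimension over $\bF$ of the $\chi$-eigenspace.
\end{defn}

\begin{lem}[Coefficient criterion]\label{lem:hw}
Let $S$ be planar over $k$, with a coordinate $x$ for which $\infty$ is a puncture. Let $N=p^f-1$. Let $F\in k[x]$ be a nonconstant polynomial whose roots are punctures and have multiplicities less than $N$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $\deg F\leq N$, then $\gamma(\chi_{F,N})=0$.
\item If $N<\deg F<2N$, then $\gamma(\chi_{F,N})\neq0$ if and only if $[x^N]F\neq0$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $\chi=\chi_{F,N}$, $H=\ker\chi$ and $w=F^{1/N}$. Let $Y$ be the projective curve with function field $k(x,w)$. A tame $\bZ/p$-cover is unramified, so $\Hom(H,\bF_p)=H^1(Y,\bF_p)$. By Artin--Schreier theory, $H^1(Y,\bF_p)\otimes k$ is equivariantly the largest subspace of $H^1(Y,\cO_Y)$ on which Frobenius is bijective. The $p^f$-power Frobenius preserves the $\chi$-eigenspace $V\subset H^1(Y,\cO_Y)$, because $\chi$ takes values in $\bF_{p^f}$. So $\gamma(\chi)\neq0$ if and only if this map is not nilpotent on $V$.

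The $\chi$-eigensheaf of the direct image of $\cO_Y$ on $\bP^1$ consists of the functions $hw$, with $h\in k(x)$, such that $\ord_c(h)+\ord_c(F)/N\geq0$ at each point $c$. At a finite point this means that $h$ is regular. At $\infty$ it means that $\ord_\infty(h)\geq\lceil\deg F/N\rceil$. In case (i) the eigensheaf is $\cO(-1)$, so $V=0$. In case (ii) it is $\cO(-2)$, and
\[
V=k[x,x^{-1}]\,w\big/\bigl(k[x]+x^{-2}k[x^{-1}]\bigr)w
\]
is the line spanned by $x^{-1}w$. The $p^f$-th power of this generator is $x^{-N-1}Fw$, whose class is $([x^N]F)\,x^{-1}w$.
\end{proof}

Tamagawa proved, by extending Raynaud's theory of theta divisors, that the average of these invariants recovers the genus. For a profinite group $H$, let $H_N$ be the kernel of $H\to H^{\ab}/N$.

\begin{thm}[{Tamagawa \cite[Theorem 0.5]{Tam03}}]\label{thm:average}
Let $C$ be a curve of genus $g$ with at least two punctures, and let $H=\Pi(C)$. Then, with $N=p^f-1$,
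\[
\lim_{f\to\infty}\frac{\dim_{\bF_p}\Hom(H_N,\bF_p)}{[H:H_N]}=g .
\]
\end{thm}

Write $H^{(r)}$ for the $r$-th closed derived subgroup of $H$, and put $H^{[r]}=H/H^{(r)}$.

\begin{defn}
Let $S$ and $S'$ be planar curves with the same number of punctures, over fields $k$ and $k'$. A \emph{map of level $r$} from $S$ to $S'$ is a surjection $\phi\colon\Pi(S)^{[r]}\to\Pi(S')^{[r]}$.
\end{defn}

Let $\phi$ be a map of level $r\geq2$, let $\chi'$ be a character of $S'$, and put $\chi=\chi'\circ\phi$. Let $H\leq\Pi(S)$ and $H'\leq\Pi(S')$ be the kernels of $\chi$ and $\chi'$. They contain the commutator subgroups, so $\Pi(S)^{(r)}\leq H^{(r-1)}$, and likewise for $S'$. Hence $\phi$ induces a surjection
\begin{equation}\label{eq:restrict}
H^{[r-1]}\longrightarrow H'^{[r-1]}
\end{equation}
which is compatible with conjugation.

\begin{lem}[Monotonicity]\label{lem:monotone}
In this situation $\gamma(\chi')\leq\gamma(\chi)$. If $r\geq3$ and the cover of $S$ defined by $H$ is planar, then so is the cover of $S'$ defined by $H'$.
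\end{lem}

\begin{proof}
By \eqref{eq:restrict}, $\Hom(H',\bF)$ embeds in $\Hom(H,\bF)$, and $\chi'$-eigenvectors go to $\chi$-eigenvectors. This gives the inequality.

The two covers are tame of the same degree, so they have the same Euler characteristic. Hence $H^{\ab}/N$ and $H'^{\ab}/N$ have the same order for $N$ prime to $p$, and \eqref{eq:restrict} identifies them. If $r\geq3$, then \eqref{eq:restrict} therefore induces a surjection $(H_N)^{\ab}\to(H'_N)^{\ab}$. By Theorem \ref{thm:average}, the genus of the second cover is at most that of the first.
\end{proof}

\section{A planar tower for each polynomial}\label{sec:tower}

\subsection{Arc-cyclic covers}

Let $S$ be planar with $n$ punctures, and let $x$ be a coordinate for which $0$ and $\infty$ are punctures. For $m\geq2$ prime to $p$, the \emph{arc-cyclic $m$-cover} attached to $x$ is the cover $y^m=x$, defined by the kernel of $\chi_{x,m}$. Over the complex numbers this character counts intersections with an arc from $0$ to $\infty$, which explains the name given in \cite{WY26}. The punctures of the cover are $0$, $\infty$ and the $m$-th roots of the other punctures of $S$. There are $2+m(n-2)$ of them.

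\begin{lem}[Planar cyclic covers]\label{lem:planar}
The cover defined by a nontrivial character of $S$ is planar if and only if the character ramifies at exactly two punctures.
\end{lem}

\begin{proof}
If it ramifies at two punctures, then by \eqref{eq:kummer} the cover is arc-cyclic, with coordinate $y$. Conversely, a nontrivial cyclic subgroup of $\mathrm{PGL}_2(k)$ of order prime to $p$ is conjugate to a group of rotations $y\mapsto\zeta y$, and the quotient map has exactly two branch points.
\end{proof}

\subsection{Two coefficient identities}

Fix $d\geq1$. For $m$ prime to $p$, consider the set of labels
\[
\cA_m=\{*\}\sqcup\bigl(\{1,\dots,d\}\times\mu_m\bigr).
\]
Given $\sigma_1,\dots,\sigma_d$, put
\begin{equation}\label{eq:beta}
\beta_*=1,\qquad \beta_{(i,\zeta)}=1-\zeta\sigma_i .
\end{equation}
When $\sigma_i^m=\lambda_i$, these are the values of $1-y$ at the punctures $y=0$ and $y=\zeta\sigma_i$ of the first floor $S_1$. In the next two lemmas, the $\sigma_i$ and the $\nu_j$ are indeterminates.

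\begin{lem}[First floor]\label{lem:first}
Let $P\in\bF[X_1,\dots,X_d]$. There are an integer $m\geq2$ prime to $p$, integers $J,h\geq1$, labels $\alpha_1,\dots,\alpha_h\in\cA_m$ and constants $c_1,\dots,c_h\in\bF^\times$ such that
\[
[u^J]\prod_{j=1}^h(1+c_j\beta_{\alpha_j}u)=P(\sigma_1^m,\dots,\sigma_d^m).
\]
\end{lem}

\begin{proof}
Let $\delta\geq1$ bound the degree of $P$ in each variable, and put $L=3\delta d$. Choose powers $b$ and $q$ of $p$ with $b>L$ and $q>L(b^L+1)$. Put
\[
m=2q+1,\qquad r_l=q+b^l+1\quad(1\leq l\leq L).
\]
Then $r_l<m$ and $m\equiv1\pmod p$. Let $(i_l,j_l)_{1\leq l\leq L}$ be a list which, for each $i\in\{1,\dots,d\}$, contains $\delta$ copies of $(i,1)$ and $2\delta$ copies of $(i,q)$. Define
\[
R_l(u)=\prod_{\zeta\in\mu_m}\bigl(1-\zeta^{-j_l}(\beta_{(i_l,\zeta)}u)^{r_l}\bigr),\qquad R=\prod_{l=1}^LR_l .
\]
Each $R_l$ is a polynomial in $u^{r_l}$ with constant term $1$. The polynomial
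\[
(1-T)^{r_l}=(1-T)(1-T^{b^l})(1-T^q)
\]
has degree less than $m$, and its coefficients at $T$ and at $T^q$ are both $-1$. Orthogonality of the characters of $\mu_m$ now gives
\begin{equation}\label{eq:part}
[u^{r_l}]R_l=-\sum_{\zeta\in\mu_m}\zeta^{-j_l}(1-\zeta\sigma_{i_l})^{r_l}=m\,\sigma_{i_l}^{j_l}=\sigma_{i_l}^{j_l}.
\end{equation}

For $I\subset\{1,\dots,L\}$ put $r_I=\sum_{l\in I}r_l$. We claim that this is the only way to write $r_I$ as $\sum_l n_lr_l$ with integers $n_l\geq0$. Indeed, $r_I<(L+1)q$, so any such expression has $\sum_l n_l\leq L$. Then both $\sum_l n_l(b^l+1)$ and $\sum_{l\in I}(b^l+1)$ are less than $q$. Division with remainder by $q$ gives $\sum_l n_l=|I|$, and then $\sum_l n_lb^l=\sum_{l\in I}b^l$. Since $n_l\leq L<b$, the claim follows from uniqueness of expansions in base $b$. By the claim and \eqref{eq:part},
\[
[u^{r_I}]R=\prod_{l\in I}\sigma_{i_l}^{j_l}.
\]

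Write $P=\sum_aP_aX_1^{a_1}\cdots X_d^{a_d}$ with $0\leq a_i\leq\delta$. For each $a$, choose a set $I(a)$ which selects $a_i$ copies of $(i,1)$ and $2a_i$ copies of $(i,q)$ for every $i$. Then $[u^{r_{I(a)}}]R=\prod_i\sigma_i^{ma_i}$. Put
\[
J=1+m\sum_{l=1}^Lr_l,\qquad A(u)=1+\sum_aP_a\,u^{J-r_{I(a)}} .
\]
Since $\deg R<J$, we obtain $[u^J](AR)=P(\sigma_1^m,\dots,\sigma_d^m)$. Finally, the polynomials $A(T)$ and $1-\zeta^{-j_l}T^{r_l}$ lie in $\bF[T]$ and have constant term $1$. So they are products of factors $1+cT$ with $c\in\bF^\times$. As $A(u)=A(\beta_*u)$, the product $AR$ has the required form.
\end{proof}

Lemma \ref{lem:hw} does not yet apply, since the elements $-c_j\beta_{\alpha_j}$ need not be punctures. On the second floor we replace each linear factor by a polynomial with four terms whose roots do come from punctures. Two of the terms reproduce the linear factor, and the other two cannot contribute to the coefficient that we extract.

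\begin{lem}[Second floor]\label{lem:second}
Let $J,h\geq1$ and $c_1,\dots,c_h\in\bF^\times$. There are an integer $M\geq2$ prime to $p$, integers $K,t_1,\dots,t_h\geq1$, and polynomials $G_1,\dots,G_h$, each a product of factors $1-\xi T$ with $\xi\in\mu_M$, such that
\[
[w^K]\prod_{j=1}^hG_j(\nu_jw)=\Bigl(\prod_{j=1}^h(-c_j^{-1}\nu_j^{t_j})\Bigr)\cdot[u^J]\prod_{j=1}^h(1+c_j\nu_j^Mu).
\]
\end{lem}

\begin{proof}
Choose a power $q\geq4$ of $p$ such that every $c_j$ lies in $\bF_q$. Put
\[
M=\prod_{j=1}^h(q^j-1),\qquad t_j=\frac{M}{q^j-1},\qquad G_j(T)=(1-c_j^{-1}T^{t_j})(1-T^{t_j})^{q^j}.
\]
At a root of $G_j$ we have $T^{t_j}\in\bF_q^\times$, and hence $T^M=1$. Since $G_j(0)=1$, the polynomial $G_j$ is a product of the required kind. From $q^jt_j=M+t_j$ we get $(1-T^{t_j})^{q^j}=1-T^{M+t_j}$, and so
\[
G_j(T)=-c_j^{-1}T^{t_j}B_j(T),\qquad B_j(T)=1+c_jT^M-c_jT^{-t_j}-T^{M+t_j}.
\]

Expand $\prod_jB_j(\nu_jw)$. The exponent of $w$ in a term is congruent modulo $M$ to $\sum_j\epsilon_jt_j$, where $\epsilon_j$ is $0$, $0$, $-1$ or $1$ according as the first, second, third or fourth summand of $B_j$ is chosen. We have $t_1\leq M/3$ and $t_{j+1}\leq t_j/4$. Hence $0<|\sum_j\epsilon_jt_j|<M$ unless every $\epsilon_j$ is zero. So only the first two summands contribute to exponents divisible by $M$, and
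\[
[w^{MJ}]\prod_jB_j(\nu_jw)=[u^J]\prod_j(1+c_j\nu_j^Mu).
\]
Take $K=MJ+\sum_jt_j$.
\end{proof}

\subsection{Detecting a polynomial}

Let $S=\bP^1_k\setminus\{0,1,\infty,\lambda_1,\dots,\lambda_d\}$ have $d+3$ punctures. Given $m$ and $M$, let $S_2\to S_1\to S$ be the tower $x=y^m$, $1-y=z^M$. A \emph{marking} of the tower is a choice of elements $\sigma_i,\nu_\alpha\in k$, for $1\leq i\leq d$ and $\alpha\in\cA_m$, with
\[
\sigma_i^m=\lambda_i,\qquad \nu_\alpha^M=\beta_\alpha,\qquad \nu_*=1,
\]
where $\beta_\alpha$ is given by \eqref{eq:beta}. The points $z=\xi\nu_\alpha$, for $\alpha\in\cA_m$ and $\xi\in\mu_M$, are then distinct nonzero punctures of $S_2$. The following is the precise form of Theorem \ref{athm:tower}.

\begin{thm}[Polynomial detection]\label{thm:tower}
Let $P\in\bF[X_1,\dots,X_d]$. There are integers $m,M,N\geq2$ prime to $p$ and integers $a_0,a_{\alpha,\xi}\geq0$, all depending only on $P$, such that for every $k$, every $S$ as above and every marking, the unit
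\[
F=z^{a_0}\prod_{\alpha\in\cA_m}\prod_{\xi\in\mu_M}(z-\xi\nu_\alpha)^{a_{\alpha,\xi}}
\]
on $S_2$ satisfies $\gamma(\chi_{F,N})\neq0$ if and only if $P(\lambda_1,\dots,\lambda_d)\neq0$.
\end{thm}

\begin{proof}
Apply Lemma \ref{lem:first} to $P$, and then Lemma \ref{lem:second} to the resulting $J,c_1,\dots,c_h$. Choose a power $Q>K$ of $p$. Collecting the linear factors according to their labels, write
\[
G(w)=(1-\nu_*w)^Q\prod_{j=1}^hG_j(\nu_{\alpha_j}w)=\prod_{\alpha,\xi}(1-\xi\nu_\alpha w)^{a_{\alpha,\xi}} .
\]
The exponents $a_{\alpha,\xi}$ depend only on $P$, and their sum $E$ exceeds $K$. The first factor equals $1-w^Q$, so it does not affect the coefficient of $w^K$. By the two lemmas,
\[
[w^K]G=\Bigl(\prod_{j=1}^h(-c_j^{-1}\nu_{\alpha_j}^{t_j})\Bigr)\cdot P(\lambda_1,\dots,\lambda_d),
\]
and the product in parentheses is nonzero.

Choose $N=p^f-1>E$ and put $a_0=N+K-E$. Then $F=z^{N+K}G(1/z)$. All its roots have multiplicity less than $N$, and $N<\deg F=N+K<2N$. Since $[z^N]F=[w^K]G$, Lemma \ref{lem:hw}(ii) finishes the proof.
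\end{proof}

\section{Control of the punctures}\label{sec:control}

Put $\Zp=\prod_{\ell\neq p}\bZ_\ell$, which is the endomorphism ring of $\bZ_{(p)}/\bZ$, and put $\Lambda(S)=\Div^0(S)\otimes\Zp$. Let $\phi$ be a map of level $r\geq1$ from $S$ to $S'$. The pullback of characters along $\phi$ is injective. By \eqref{eq:kummer} the two curves have the same finite number of characters of each order, so the pullback is bijective. Through \eqref{eq:kummer}, its inverse is given by a $\Zp$-linear isomorphism
\[
\psi\colon\Lambda(S)\longrightarrow\Lambda(S').
\]

\begin{defn}
The map $\phi$ \emph{matches the punctures} if $\psi$ is induced by a bijection $e\mapsto e'$ from the punctures of $S$ to those of $S'$.
\end{defn}

In that case $\chi_{F',N}\circ\phi=\chi_{F,N}$ whenever $F$ and $F'$ are units whose divisors correspond under the bijection. We first obtain this property up to a scalar, from the fact that the arc-cyclic covers are exactly the planar cyclic covers.

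\begin{lem}[Arcs determine punctures]\label{lem:arcs}
If $\phi$ has level at least $3$, then there are a bijection $e\mapsto e'$ of the punctures and a unit $\kappa\in\Zp$ such that $\psi(\sum_e n_ee)=\kappa\sum_e n_ee'$.
\end{lem}

\begin{proof}
Let $e_1\neq e_2$ be punctures of $S$. By Lemmas \ref{lem:planar} and \ref{lem:monotone}, the reduction of $\psi(e_1-e_2)$ modulo any $N\geq2$ prime to $p$ is supported on two punctures. Hence so is $\psi(e_1-e_2)$ itself. As it is part of a basis, it is a unit times a difference of two punctures.

Fix a puncture $e_0$. The vectors $\psi(e-e_0)$, for $e\neq e_0$, form a basis of $\Lambda(S')$. View their supports as the edges of a graph on the punctures of $S'$. By linear independence, these edges are distinct and no three form a triangle. Any two of them meet, since the difference of the two vectors is again supported on two punctures. So all the edges have a common vertex $e_0'$. We get a bijection $e\mapsto e'$ and units $\kappa_e$ with $\psi(e-e_0)=\kappa_e(e'-e_0')$. For distinct $e_1,e_2\neq e_0$, the vector
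\[
\psi(e_1-e_2)=\kappa_{e_1}e_1'-\kappa_{e_2}e_2'-(\kappa_{e_1}-\kappa_{e_2})e_0'
\]
is supported on two punctures. Therefore $\kappa_{e_1}=\kappa_{e_2}$.
\end{proof}

The next proposition plays the role of the recovery of the field structure in \cite[\S 5]{Tam03}.

\begin{prop}[Removing the scalar]\label{prop:scalar}
If $\phi$ has level at least $3$, then $\phi$ matches the punctures for a suitable choice of the embedding $\bF\subset k'$.
\end{prop}

\begin{proof}
Let $\kappa$ be as in Lemma \ref{lem:arcs} and put $\rho=\kappa^{-1}$. It suffices to show that $c\mapsto c^\rho$ defines a field automorphism of $\bF$. Indeed, composing the embedding $\bF\subset k'$ with this automorphism multiplies $\psi$ by $\rho$.

Choose coordinates on $S$ and $S'$ in which $0,1,\infty$ are corresponding punctures. Let $N=p^f-1\geq3$, and write $\langle a\rangle\in\{0,\dots,N-1\}$ for the residue of $a$ modulo $N$. For $0<a,b<N$, let $\chi_{a,b}$ and $\chi'_{a,b}$ be the $\mu_N$-valued Kummer characters of $x^{N-a}(x-1)^{N-b}$ on the two curves. By Lemma \ref{lem:hw}, each of them has nonzero invariant if and only if $a+b<N$ and $\binom{N-b}{a}\not\equiv0\pmod p$. By Lucas' theorem, the second condition says that $a$ and $b$ add without carries in base $p$.

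Suppose that both conditions hold. We have $\chi'_{a,b}\circ\phi=\chi_{\langle\rho a\rangle,\langle\rho b\rangle}$, and this character has nonzero invariant by Lemma \ref{lem:monotone}. So $\langle\rho a\rangle+\langle\rho b\rangle<N$, that is,
\[
\langle\rho(a+b)\rangle=\langle\rho a\rangle+\langle\rho b\rangle .
\]
The number $N-1$ is obtained by adding up, without carries, $p-2$ copies of $1$ and $p-1$ copies of each of $p,\dots,p^{f-1}$. Hence
\[
N-\langle\rho\rangle=\langle\rho(N-1)\rangle=(p-1)\sum_{i=0}^{f-1}\langle\rho p^i\rangle-\langle\rho\rangle .
\]
Multiplication by $p$ permutes the $f$ digits of a residue cyclically. So $(p-1)\sum_i\langle\rho p^i\rangle$ is $N$ times the sum of the digits of $\langle\rho\rangle$. This sum is therefore $1$, and $\langle\rho\rangle$ is a power of $p$. Thus $c\mapsto c^\rho$ is a power of Frobenius on $\bF_{p^f}$ for every $f\geq2$.
\end{proof}

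We can now climb one floor of a tower. This is our counterpart of the boundary lifting theorem of \cite[\S 3]{WY26}.

\begin{thm}[Lifting the matching]\label{thm:lift}
Let $\phi$ be a map of level $r\geq4$ from $S$ to $S'$ which matches the punctures. Let $x$ and $x'$ be coordinates in which $0,1,\infty$ are corresponding punctures, and let $S_1$ and $S_1'$ be the arc-cyclic covers $y^m=x$ and $y'^m=x'$. Then $\phi$ induces a map $\phi_1$ of level $r-1$ from $S_1$ to $S_1'$ which matches the punctures. After $y'$ is multiplied by a suitable element of $\mu_m$, the matching has the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item It sends $0,1,\infty$ to $0,1,\infty$.
\item If $\lambda\neq0,\infty$ is a puncture of $S$ and $\sigma^m=\lambda$, then $(\sigma')^m=\lambda'$ and $(\zeta\sigma)'=\zeta\sigma'$ for all $\zeta\in\mu_m$.
\end{enumerate}
\end{thm}

\begin{proof}
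We have $\chi_{x',m}\circ\phi=\chi_{x,m}$, and the two covers are planar with the same number of punctures. So \eqref{eq:restrict} is a map $\phi_1$ of level $r-1\geq3$. By Lemma \ref{lem:arcs}, the associated isomorphism $\psi_1$ is given by a bijection of the punctures and a unit $\kappa$.

Under \eqref{eq:kummer}, restriction of characters to a cover is pullback of divisors. So for each puncture $\lambda\neq0,\infty$ of $S$, pulling back the divisor $(\lambda)-(\infty)$ gives
\[
\psi_1\Bigl(\sum_{\sigma^m=\lambda}(\sigma)-m(\infty)\Bigr)=\sum_{\tau^m=\lambda'}(\tau)-m(\infty).
\]
On the left, the coefficient $\kappa$ occurs at $m\geq2$ punctures. On the right, the only nonzero coefficient which occurs more than once is $1$. Hence $\kappa=1$, the fiber over $\lambda$ is matched with the fiber over $\lambda'$, and $\infty$ is matched with $\infty$. The only puncture left on either side is $0$.

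Conjugation by $g\in\Pi(S)^{[r]}$ acts on $\Lambda(S_1)$ through the rotation of the $y$-line determined by $\chi_{x,m}(g)$. Conjugation by $\phi(g)$ acts on $\Lambda(S_1')$ through the same rotation of the $y'$-line, and $\psi_1$ intertwines the two actions. A bijection of punctures is determined by its effect on divisors of degree $0$. Hence the matching commutes with $\mu_m$, which proves (ii). It sends $1$ to some $\zeta_0\in\mu_m$. Replacing $y'$ by $y'/\zeta_0$ gives (i) and preserves (ii).
\end{proof}

\section{The moduli space}\label{sec:moduli}

Put $d=n-3$. Let $M^{\mathrm{ord}}\subset\operatorname{Spec}\bF_p[X_1,\dots,X_d]$ be the open set on which $0,1,X_1,\dots,X_d$ are distinct. It parametrizes planar curves with $n$ ordered punctures, and $M_{0,n}$ is its quotient by the symmetric group.

\begin{proof}[Proof of Theorem \ref{athm:main}]
If $n=3$, then $M_{0,n}$ is a point and there is nothing to prove. Assume $n\geq4$, and let $S$ and $S'$ be curves over $k$ and $k'$ which represent $s$ and $s'$.

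The specialization map shows that (i) implies (ii). Suppose that (ii) holds, and let $j$ be the index of the image. The image is the tame fundamental group of a cover of $S'$ of degree $j$. For a prime $\ell\neq p$, its abelianization modulo $\ell$ has rank $1+j(n-2)$. This rank is at most $n-1$, so $j=1$. The homomorphism is thus surjective, and (iii) follows.

Suppose that (iii) holds. For each open normal subgroup $V$ of $\Pi(S')^{[5]}$, the set of surjections $\Pi(S)\to\Pi(S')^{[5]}/V$ is nonempty. It is finite because $\Pi(S)$ is finitely generated. An element of the inverse limit of these sets gives a map $\phi$ of level $5$ from $S$ to $S'$. By Proposition \ref{prop:scalar}, we may assume that $\phi$ matches the punctures. Choose coordinates $x$ and $x'$ in which the matching reads
\[
(0,1,\infty,\lambda_1,\dots,\lambda_d)\longmapsto(0,1,\infty,\lambda_1',\dots,\lambda_d').
\]
Let $P\in\bF_p[X_1,\dots,X_d]$ satisfy $P(\lambda_1,\dots,\lambda_d)=0$. We claim that $P(\lambda_1',\dots,\lambda_d')=0$.

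Take the integers provided by Theorem \ref{thm:tower} for $P$, and choose a marking $(\sigma_i,\nu_\alpha)$ of the tower over $S$. Apply Theorem \ref{thm:lift} to $\phi$, with the coordinates $x,x'$ and the integer $m$. We obtain a map $\phi_1$ of level $4$ from $S_1$ to $S_1'$. It matches $0,1,\infty$ with $0,1,\infty$, and $\zeta\sigma_i$ with $\zeta\sigma_i'$, where $(\sigma_i')^m=\lambda_i'$. Define $\beta_\alpha'$ from the $\sigma_i'$ by \eqref{eq:beta}. In the coordinates $1-y$ and $1-y'$, the points $0,1,\infty$ are again corresponding punctures, and $\beta_\alpha$ is matched with $\beta_\alpha'$.

Apply Theorem \ref{thm:lift} to $\phi_1$, with these coordinates and the integer $M$. We obtain a map $\phi_2$ of level $3$ from $S_2$ to $S_2'$. It matches $0,1,\infty$ with $0,1,\infty$, and $\xi\nu_\alpha$ with $\xi\nu_\alpha'$, where $(\nu_\alpha')^M=\beta_\alpha'$ and $\nu_*'=1$. So $(\sigma_i',\nu_\alpha')$ is a marking of the tower over $S'$.

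Let $F$ and $F'$ be the units that Theorem \ref{thm:tower} attaches to the two markings. Their divisors correspond, so $\chi_{F',N}\circ\phi_2=\chi_{F,N}$. By Lemma \ref{lem:monotone} and Theorem \ref{thm:tower} for $S$,
\[
\gamma(\chi_{F',N})\leq\gamma(\chi_{F,N})=0 .
\]
Theorem \ref{thm:tower} for $S'$ now gives the claim.

The $\lambda_i$ and $\lambda_i'$ were fixed before $P$ was chosen. So the point of $M^{\mathrm{ord}}$ defined by $(\lambda_i')$ lies in the closure of the point defined by $(\lambda_i)$. Projecting to $M_{0,n}$ gives (i).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:isom}]
Suppose that $\Pi(S)\cong\Pi(C)$. A nontrivial tame fundamental group determines the genus and the number of punctures \cite[Theorem 0.1]{Tam03}. So $C$ defines a point of $M_{0,n}$. By Theorem \ref{athm:main}, each of the two points lies in the closure of the other, and hence they are equal. The converse holds because the tame fundamental group depends only on the point.
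\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:homeo}]
For every finite group $G$, the preimage of $U_G$ in $M^{\mathrm{ord}}\otimes\bF$ is open \cite[\S 2.2]{HYZ24}. The map $M^{\mathrm{ord}}\otimes\bF\to M_{0,n}$ is closed and surjective, so $U_G$ is open.

Let $Z\subset M_{0,n}$ be closed, with generic points $s_1,\dots,s_r$, and let $s'\notin Z$. By Theorem \ref{athm:main}, for each $i$ the group $\Pi(s')$ has a finite quotient $G_i$ of derived length at most $5$ which is not a quotient of $\Pi(s_i)$. Let $G$ be the image of $\Pi(s')$ in $\prod_iG_i$. It has derived length at most $5$, and $s'\in U_G$. Since $G$ surjects onto every $G_i$, the open set $U_G$ contains none of the $s_i$, and so it is disjoint from $Z$. This proves the first assertion.

The map $M_{0,n}\to\Pi_{0,n}$ is bijective by Corollary \ref{cor:isom}. The topologies on both sides are generated by the sets $U_G$, so it is a homeomorphism.
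\end{proof}

\end{document}
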